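# $L^2$ harmonic forms on monopole and Higgs moduli spaces: the conjectures of Sen and Hausel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Sen's conjecture on the $L^2$ harmonic forms of the $SU(2)$ monopole moduli spaces, in every charge. We also prove that the moduli space of $SL_n$-Higgs bundles of degree coprime to $n$ has no nonzero $L^2$ harmonic form. For $n=2$ this is Hausel's conjecture. The proofs use only the order of growth of a Kähler potential, and no asymptotic expansion of the metric. They rest on two spectral gap estimates for compact Kähler manifolds.

## 1. Introduction

Moroianu [Mo] compares the $L^2$ kernels of Dirac operators for conformally related metrics on a manifold with fibered boundary, assuming that the operators along the fibers are invertible. Without invertibility the fibered boundary operator is not Fredholm, and he obtains only finiteness of the kernel, under a constant rank hypothesis.

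The main geometric problems behind this theory violate the assumptions in two ways. The operator is $d+d^*$, which is never invertible on the fibers. The spaces are moduli spaces of monopoles and Higgs bundles, whose fibrations at infinity degenerate. We solve these two problems.

Write $\mathcal H^j(M)$ for the space of complex $L^2$ harmonic $j$-forms, and put $H^j_!(M)=\operatorname{im}(H^j_c(M)\to H^j(M))$.

Let $\widetilde M^0_k$ be the moduli space of strongly centred $SU(2)$ monopoles of charge $k\ge2$. It is a complete hyperkähler manifold of real dimension $4k-4$ with an isometric action of $\mathbb Z/k$. Let $\mathcal H^j_\ell\subset\mathcal H^j(\widetilde M_k^0)$ be the subspace where the generator acts by $e^{2\pi i\ell/k}$.

**Theorem A (Sen's conjecture [Se]).** *For every $k\geq 2$,*
$$\dim\mathcal H^j_\ell=\begin{cases}1&\text{if } j=2k-2\text{ and }\gcd(k,\ell)=1,\\0&\text{otherwise.}\end{cases}$$

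**Theorem B.** *Let $\mathcal M$ be the moduli space of stable trace-free Higgs bundles of rank $n\ge2$, with fixed determinant of degree $d$ coprime to $n$, on a compact Riemann surface of genus at least $2$. For Hitchin's metric, $\mathcal H^*(\mathcal M)=0$.*

### Previous results

Hitchin [Hi2] proved that on both families $\mathcal H^j$ vanishes outside the middle degree.

For monopoles, Segal and Selby [SS] computed $H^*_!$ and so obtained the lower bound in Theorem A. The case $k=2$ is due to Sen and Hitchin [Se, Hi2]; see also [HHM]. Fritzsch, Kottke and Singer [FKS] announced a compactification with corners and derived from it the part $\gcd(k,\ell)=1$. Using that compactification, Kottke and Rochon [KR] proved the case $k=3$. To my knowledge the full conjecture was open for every $k\ge4$. The related Vafa–Witten conjecture is treated in [KR, DR].

For Higgs bundles, Hitchin posed the problem in 1995 (see [Ha2]). Hausel [Ha1] proved $H^*_!=0$ in rank $2$ and conjectured Theorem B in that rank. Heinloth [He] proved $H_!^*=0$ for $PGL_n$. I know of no earlier upper bound for the middle-degree space $\mathcal H(\mathcal M)$.

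### Method

We close up a ball of radius $R$ in the moduli space to a Kähler metric on a fixed projective compactification. We control only the Kähler class of this metric and the sup norm of its potential. Sections 2 and 3 show that this suffices for a spectral gap of order $R^{-2}$ on all forms. Every $L^2$ harmonic form is therefore a limit of harmonic forms on the compactification. Section 4 turns this into a bound in terms of cycles, and Sections 5 and 6 apply the bound.

### Standard facts

Cohomology has complex coefficients, $d^c=i(\bar\partial-\partial)$, and $C$ denotes a constant independent of the large parameter. We use the following results.

* **(F1)** On a complete manifold, $L^2$ harmonic forms are closed and coclosed, and the image of $\mathcal H^j\to H^j$ contains $H^j_!$ (see [SS]).
* **(F2)** If $f:X\to Y$ is a morphism of projective varieties with $X$ smooth, then $Rf_*\mathbb C$ is a direct sum of shifts of simple perverse sheaves $\mathcal P$. For an ample class $L$ on $Y$, the maps $L^j:H^{-j}(Y,\mathcal P)\to H^j(Y,\mathcal P)$ are isomorphisms [BBD].
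* **(F3)** If $\mathcal P$ is perverse on a Stein manifold $U$, then $H^j(U,\mathcal P)=0$ for $j>0$ and $H^j_c(U,\mathcal P)=0$ for $j<0$ [KS, §10.3].
* **(F4)** Let $S$ be a closed subvariety of a smooth projective $X$, and let $\tilde S$ be the disjoint union of resolutions of its components. The maps from $H^*(X)$ to $H^*(S)$ and to $H^*(\tilde S)$ have the same kernel [De, 8.2.7]. Dually, $H_*(S)$ and $H_*(\tilde S)$ have the same image in $H_*(X)$.

## 2. The spectral gap and the Kähler potential

Let $(X,\omega)$ be compact Kähler. Let $\lambda$ be the least positive eigenvalue of the Hodge Laplacian on forms of all degrees, and put $P(\omega)=1/\lambda$. Then $P^{1/2}$ is the least constant such that every exact form $v$ has a primitive of norm at most $P^{1/2}\|v\|$. Consequently
$$P(\omega)=\sup_{\beta,\beta'}\frac{\left|\int_X\beta\wedge d\beta'\right|^2}{\|d\beta\|^2\,\|d\beta'\|^2}.\tag{1}$$
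The supremum is attained when $\beta$ is a coexact $\lambda$-eigenform and $d\beta'=*\bar\beta$.

**Proposition 2.1.** *If $\omega$ and $\omega+dd^c\psi$ are Kähler forms, then*
$$|P(\omega+dd^c\psi)-P(\omega)|\le16\,\|\psi\|_\infty .$$

*Proof.* Put $\omega_s=\omega+s\,dd^c\psi$ for $0\le s\le 1$, and let $\Lambda$ be contraction with $\omega_s$. For a fixed form $\gamma$,
$$\tfrac d{ds}\|\gamma\|_s^2=\langle[\Lambda,dd^c\psi\wedge\cdot\,]\gamma,\gamma\rangle_s .$$
To see this, diagonalize $dd^c\psi$ at a point, with eigenvalues $a_j$. On a monomial of degree $k_j\in\{0,1,2\}$ in the $j$-th variable, both integrands equal $\sum a_j(1-k_j)|\gamma|^2$.

In terms of graded commutators, $dd^c\psi\wedge\cdot=[d,[d^c,\psi]]$. Since $\Lambda$ commutes with $\psi$,
$$[\Lambda,dd^c\psi\wedge\cdot\,]=[[\Lambda,d],[d^c,\psi]]+[d,[[\Lambda,d^c],\psi]].$$
By the Kähler identities this is a sum of eight terms. Each is, up to sign, a composition of multiplication by $\psi$ with two of $d,d^c,d^*,d^{c*}$. These four operators preserve the $\lambda$-eigenspace and have norm at most $\sqrt\lambda$ on it. Move the operators standing to the left of $\psi$ to the other side of the inner product. For a $\lambda$-eigenform $\gamma$ of $\omega_s$ this gives
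$$\left|\tfrac d{ds}\|\gamma\|_s^2\right|\le8\lambda\|\psi\|_\infty\|\gamma\|^2_s .$$

By (1), the function $P(s)=P(\omega_s)$ is Lipschitz. At a point of differentiability, its derivative equals that of the quotient in (1) for a fixed maximizing pair. Both forms in the denominator are then $\lambda$-eigenforms. Hence $|P'|/P\le16\lambda\|\psi\|_\infty$, that is, $|P'|\le16\|\psi\|_\infty$. ∎

For functions, the first variation of eigenvalues in a Kähler class is studied in [AJK]. On Riemann surfaces, bounds on reciprocal eigenvalues by the oscillation of the potential appear in [Li]. Obtaining a spectral gap from the Kähler identities is in the spirit of [Gr].

## 3. Collapsing Kähler classes

The *Hodge norm* of a cohomology class is the $L^2$ norm of its harmonic representative. By the Hodge–Riemann relations it depends only on the Kähler class.

Let $X$ be smooth projective of pure dimension, and let $\omega_0$ be a Kähler form whose class is a multiple of an ample class. Let $f:X\to\mathbb P^m$ be a morphism. Let $\eta$ be the pullback of a closed semipositive $(1,1)$-form representing a positive multiple of the hyperplane class. On $H^*(X)$, let $L$ be cup product with $[\eta]$, let $|\cdot|$ be a fixed norm, and let $\|\cdot\|_T$ be the Hodge norm of $[\omega_0+T\eta]$.

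**Theorem 3.1.** *There is a constant $C$ such that for all $T\ge1$:*

1. *$P(\omega_0+T\eta)\le CT$.*
2. *$\|b\|_T\le C|b|$ for all $b\in\ker L$.*
3. *Every $a\in H^*(X)$ can be written $a=b+TLy+y'$, where $b\in\ker L$ and*
$$|b|+\|y\|_T\le C\|a\|_T,\qquad\|y'\|_T\le C\|TLa\|_T .$$

No assumption is made on the fibers of $f$. The theorem is trivial for $m=0$, which is the only case needed for Theorem B. In general, we use Proposition 2.1 to move $\eta$ away from the singular fibers.

### 3.1. Reduction to a product of lines

Let $Y=(\mathbb P^1)^m\to\mathbb P^m$ be the symmetrization map followed by a general projective transformation. By Kleiman's transversality theorem [Kl], $X'=X\times_{\mathbb P^m}Y$ is smooth. The projection $\pi:X'\to X$ is finite of degree $m!$, so $\pi^*[\omega_0]$ contains a Kähler form $\omega'$.

Let $f_i:X'\to\mathbb P^1$ be the projections. For any nonnegative $2$-forms $\vartheta_i$ on $\mathbb P^1$ with a suitable common integral, $\pi^*\eta$ is cohomologous to $\eta'=\sum f_i^*\vartheta_i$. Suppose that statements 1–3 hold for $(X',\omega',\eta')$.

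By the $\partial\bar\partial$-lemma and Proposition 2.1,
$$P\big((1-\delta)\pi^*\omega_0+\delta\omega'+T\pi^*\eta\big)\le CT\qquad(0<\delta\le\tfrac12).$$
Apply (1) to forms pulled back from $X$, and let $\delta\to0$. The pointwise norms and the volume forms stay bounded, so dominated convergence gives statement 1 on $X$.

On cohomology, $\pi^*$ multiplies Hodge norms by $\sqrt{m!}$. Its transpose $\pi_*$ has the same operator norm, commutes with $L$, and satisfies $\pi_*\pi^*=m!$. So statements 2 and 3 descend too.

We may therefore assume that $f=(f_1,\dots,f_m):X\to Y$ and $\eta=\sum f_i^*\vartheta_i$, where we are free to choose the $\vartheta_i$.

### 3.2. Choice of discs

By Sard's theorem there is $p\in Y$ such that, for every nonempty $I\subset\{1,\dots,m\}$, the point $p_I$ is a regular value of $f_I=(f_i)_{i\in I}$. Choose coordinates $z_i$ centred at $p_i$, scaled so that each $f_I$ is a submersion over $\{|z_i|\le6,\ i\in I\}$. Put $\mathbb D=\{|z|<4\}$ and $F_i=f_i^{-1}(0)$.

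By a partition of unity, the coordinate vector fields on $\overline{\mathbb D}$ have lifts under $f_i$ that annihilate $f_j$ wherever $|f_j|\le5$, for all $j\neq i$. Radial transport gives trivializations
$$f_i^{-1}(\overline{\mathbb D})\cong\overline{\mathbb D}\times F_i.\tag{2}$$
For $j\ne i$, the set $\{|f_j|<5\}$ and the function $f_j$ on it are pulled back from $F_i$ under (2).

Take $\vartheta_i=\sigma(z_i)\,dx_i\wedge dy_i$, with $\sigma\ge0$ smooth and supported in the unit disc. In the unit disc choose an open disc $\Delta^-$ and a closed disc $\Delta^+$ with disjoint closures. Define $w:\mathbb P^1\to\{-1,0,1\}$ to be $\pm1$ on $\Delta^\pm$ and $0$ on the remaining half-open annulus $A$. Put
$$W=\sum_i w(z_i),\qquad Y_\nu=\{W\le\nu\},\qquad X_\nu=f^{-1}(Y_\nu).$$
These sets are open.

### 3.3. A topological lemma

Fix a decomposition as in (F2), and put $E^j=\bigoplus_{\mathcal P}H^j(Y,\mathcal P)$. Then $H^*(X)=\bigoplus E^j$, the operator $L$ maps $E^j$ to $E^{j+2}$, and $L^j:E^{-j}\cong E^j$. The next lemma is a variant of the flag description of the perverse filtration in [dCM].

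**Lemma 3.2.** *The image of $H^*_c(X_\nu)\to H^*(X)$ is $\bigoplus_{j\ge-\nu}E^j$. An element of its kernel already vanishes in $H^*_c(X_{\nu+1})$.*

*Proof.* Fix a summand $\mathcal P$. Consider a product $S\subset Y$ with $a$ factors $\Delta^-$, $b$ factors $\Delta^+$, and all other factors equal to $A$. We claim that
$$H^j_c(S,\mathcal P)=0\quad\text{unless } j=a-b=-W|_S.\tag{3}$$

First replace all the factors $A$ by the open disc $O=\mathbb P^1\setminus\Delta^+$, or all of them by the closed disc $Q=\mathbb P^1\setminus\Delta^-$. Call the result $S'$, and let $I$ index the $a+b$ small discs.

By (2), $f^{-1}(S')$ is a trivial bundle over the product of the small discs. The direct image with compact supports of $\mathcal P|_{S'}$ on that product therefore has constant cohomology sheaves, being a summand of a complex with this property. On a general slice $z_I=\text{const}$, the complex $\mathcal P'=\mathcal P|_{\rm slice}[-a-b]$ is perverse. Each open disc $\Delta^-$ shifts degrees by $2$, so
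$$H^j_c(S',\mathcal P)\cong H_c^{j-a+b}(S'\cap\text{slice},\mathcal P').$$
By (F3), this vanishes for $j<a-b$ in the case of $O$. Taking a limit over open polydiscs, it vanishes for $j>a-b$ in the case of $Q$.

Now restore the factors $A$ one at a time. The long exact sequence of $O=\Delta^-\sqcup A$ preserves the first vanishing statement. That of $Q=A\sqcup\Delta^+$ preserves the second. This proves (3).

The sets $S$ partition $Y$. Hence $H^j_c(Y_\nu,\mathcal P)=0$ for $j<-\nu$, and $H^j(Y\setminus Y_\nu,\mathcal P)=0$ for $j\ge-\nu$. So $H^j_c(Y_\nu,\mathcal P)\to H^j(Y,\mathcal P)$ is onto for $j\ge-\nu$ and injective for $j>-\nu$. The first assertion follows. For the second, a nonzero class on $Y_\nu$ has $j\geq-\nu>-(\nu+1)$, so injectivity applies on $Y_{\nu+1}$. ∎

### 3.4. A weighted estimate

Define $w'\ge w$ in the same way as $w$, with $-1$ on a closed disc inside $\Delta^-$ and $+1$ on a slightly larger open disc containing $\Delta^+$. Put $W'=\sum w'(z_i)$, and regard $W,W'$ as functions on $X$. Using the fixed metric $\omega_0$, set $\|v\|_W^2=\int_XT^{W}|v|^2$, and similarly for $W'$. For $a=\sum a^j\in\bigoplus E^j$ put
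$$n_T(a)=\sum_jT^{-j/2}|a^j|.$$

**Lemma 3.3.**

1. *Every exact $L^2$ form $v$ has a primitive $\beta$ with $\|\beta\|_W\le C\sqrt T\,\|v\|_{W'}$.*
2. *Every closed $L^2$ form $v$ satisfies $n_T([v])\le C\|v\|_{W'}$.*
3. *Every class $a$ has a representative $v$ with $\|v\|_W\le Cn_T(a)$.*

*Proof.* The set $\{W'\le\nu\}$ is a compact subset of $X_\nu$. Choose increasing compact smooth domains $V_\nu$ with $\{W'\le\nu\}\subset V_\nu\subset X_\nu$. Thus $V_{-m-1}=\emptyset$ and $V_m=X$.

Let $\mathcal S$ be the Hilbert space of exact, or of closed, $L^2$ forms. Let $\mathcal S_\nu$ consist of those supported in $V_\nu$. Restriction of $\mathcal S$ to $X\setminus V_\nu$ has closed range. Indeed, on a smooth domain the exact $L^2$ forms make up a closed subspace, and they have $H^1$ primitives, which extend to $X$. Passing to closed forms adds a finite-dimensional space.

Write $v=\sum v_\nu$ with $v_\nu\in\mathcal S_\nu\ominus\mathcal S_{\nu-1}$. The open mapping theorem gives
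$$\|v_\nu\|\le\operatorname{dist}(v,\mathcal S_{\nu-1})\le C\|v\|_{L^2(X\setminus V_{\nu-1})}\le CT^{-\nu/2}\|v\|_{W'}.$$
Since $[v_\nu]\in\bigoplus_{j\ge-\nu}E^j$, statement 2 follows.

If $v$ is exact, Lemma 3.2 gives each $v_\nu$ an $L^2$ primitive vanishing outside $X_{\nu+1}$. Let $\beta_\nu$ be the one of least norm. By the closed graph theorem, $\|\beta_\nu\|\le C\|v_\nu\|$. Also $\|\beta_\nu\|_W\le T^{(\nu+1)/2}\|\beta_\nu\|$. Summing proves statement 1.

Statement 3 holds because a basis of $E^j$ has representatives supported in $X_{-j}$. ∎

### 3.5. Exchanging the metric for a weight

On forms on $\mathbb D$, put $\|\gamma\|_w^2=\int T^w|\gamma|^2$. Let $\|\cdot\|_{\rm met}$ be the norm of the metric $(1+T\sigma)|dz|^2$. In terms of the components of degrees $0,1,2$,
$$\|\gamma\|_{\rm met}^2=\int(1+T\sigma)|\gamma_0|^2+|\gamma_1|^2+(1+T\sigma)^{-1}|\gamma_2|^2 .$$

Call an $L^2$-bounded operator $\Phi$ *admissible* if $\Phi=1-dK-Kd$ on smooth forms, in the sense of distributions. Here $K$ must be $L^2$-bounded of degree $-1$, with Schwartz kernel supported in $\{|z|\le3\}^2$. By density the identity extends to $L^2$ forms with $L^2$ differential, and $\Phi$ commutes with $d$. Compositions of admissible operators are admissible. So are their transposes for the pairing $\int\gamma\wedge\gamma'$.

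**Lemma 3.4.** *There are admissible operators $\Phi,\Psi$, independent of $T$, such that*
$$\|\Phi\gamma\|_{w'}\le C\|\gamma\|_{\rm met},\qquad\|\Psi\gamma\|_{\rm met}\le C\|\gamma\|_w .$$

*Proof.* It suffices to construct an admissible $\Phi$ with $\|\Phi\gamma\|_w\le C\|\gamma\|_{\rm met}$ for an arbitrary pair of discs $\Delta^\pm$. This applies to $w'$. It also applies to $-w$, and transposition then gives $\Psi$, because $\|\cdot\|_{\rm met}$ is self-dual and $\|\cdot\|_{-w}$ is dual to $\|\cdot\|_w$.

Let $\Omega=\{|z|<3\}$ and $\operatorname{av}\gamma=\int\sigma\gamma_0/\int\sigma$. Hodge theory on $\Omega$ gives a bounded operator $G$ with $dG+Gd=1-\operatorname{av}$. Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near the closed unit disc. The homotopy $\chi G$ defines the admissible operator
$$\Phi'\gamma=(1-\chi)\gamma+\chi\operatorname{av}\gamma-d\chi\wedge G\gamma .$$

Next let $\Omega'=\Omega\setminus\Delta^+$. Choose a smooth $2$-form $\tau$ of integral $1$ supported in $\Delta^-$, and $\chi'\in C_c^\infty(\Omega')$ equal to $1$ on $\operatorname{supp}d\chi$. For a $2$-form $v$ on $\Omega'$, let $G'v$ be the least-norm primitive of $v-\tau\int v$ in the domain of the minimal closed extension of $d$. It exists and depends boundedly on $v$, since $\Omega'$ is a connected smooth domain. Extend it by zero.

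The homotopy equal to $G'\chi'$ on $2$-forms, and to zero in other degrees, defines an operator $\Phi''$ with
$$\Phi''\gamma_0=\gamma_0,\qquad\Phi''\gamma_1=\gamma_1-G'(\chi'd\gamma_1),\qquad\Phi''\gamma_2=(1-\chi')\gamma_2+\tau\!\int\chi'\gamma_2 .$$
It is bounded on $1$-forms, because $\chi'd\gamma_1=d(\chi'\gamma_1)-d\chi'\wedge\gamma_1$ and $\|G'd(\chi'\gamma_1)\|\le\|\chi'\gamma_1\|$.

Put $\Phi=\Phi''\Phi'$. It has two properties:

* On $\Delta^+$, the form $\Phi\gamma$ is the constant $\operatorname{av}\gamma$. Moreover $\sqrt T\,|\operatorname{av}\gamma|\le C\|\gamma\|_{\rm met}$.
* If $v$ is a $2$-form supported in the closed unit disc, then $\Phi v$ is a multiple of $\tau$.

Write $\gamma=\gamma'+v$, where $v$ is the part of $\gamma_2$ over the unit disc. Then $\|\gamma'\|\le\|\gamma\|_{\rm met}$ and $\|v\|\le C\sqrt T\|\gamma\|_{\rm met}$. The first property gives $\|\Phi\gamma'\|_w\le C\|\gamma\|_{\rm met}$. The second gives $\|\Phi v\|_w\le CT^{-1/2}\|v\|$. ∎

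Write $\Psi\Phi=1-dK-Kd$. Since $K$ is a fixed bounded operator of degree $-1$, its norm for $\|\cdot\|_{\rm met}$ is at most $C\sqrt T$.

### 3.6. Proof of Theorem 3.1

For $0\le i\le m$, let $\|\cdot\|_{i,w}$ be the $L^2$ norm on $X$ for the metric $\omega_0+T\sum_{j>i}f_j^*\vartheta_j$ with weight $\prod_{j\le i}T^{w(f_j)}$. For $i=0$ this is the norm of $\omega_0+T\eta$. For $i=m$ it is $\|\cdot\|_W$. Define $\|\cdot\|_{i,w'}$ in the same way.

Under (2), the metrics defining the norms with indices $i-1$ and $i$ are uniformly equivalent to product metrics on $\mathbb D\times F_i$, and the weights are products. These norms are thus uniformly equivalent to Hilbert tensor product norms, with the same factor on $F_i$.

Define $\Phi_i=\Phi\otimes1$ and $\Psi_i=\Psi\otimes1$ on $\mathbb D\times F_i$, extended by the identity to $X$. Define $K_i=K\otimes1$, extended by zero. Then $1=\Psi_i\Phi_i+dK_i+K_id$, and
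$$\|\Phi_iv\|_{i,w'}\le C\|v\|_{i-1,w'},\qquad\|\Psi_iv\|_{i-1,w}\le C\|v\|_{i,w},\qquad\|K_iv\|_{i-1,w}\le C\sqrt T\|v\|_{i-1,w'} .$$

If $v$ is exact and $\Phi_iv=d\beta$, then $v=d(\Psi_i\beta+K_iv)$. Starting from Lemma 3.3, descending induction on $i$ therefore gives every exact $v$ a primitive with $\|\beta\|_{i,w}\le C\sqrt T\|v\|_{i,w'}$. The case $i=0$ is statement 1.

The operators $\Phi_i,\Psi_i$ preserve cohomology classes. So Lemma 3.3 also gives
$$C^{-1}n_T(a)\le\|a\|_T\le Cn_T(a).$$
Hard Lefschetz gives $\ker L\subset\bigoplus_{j\ge0}E^j$, which proves statement 2.

It also gives $\ker L\subset(\ker L\cap E^0)+\operatorname{im}L$. Let $S_T$ act on $E^j$ by $T^{-j/2}$, so that $S_T\,TL=LS_T$. By linear algebra we can write $S_Ta=b+Ly_1+y_2$, with $b\in\ker L\cap E^0$ and
$$|b|+|y_1|\le C|S_Ta|,\qquad|y_2|\le C|LS_Ta|.$$
Applying $S_T^{-1}$ proves statement 3. ∎

## 4. $L^2$ harmonic forms on affine varieties

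Let $M$ be a smooth connected affine variety of complex dimension $N$, with a complete Kähler metric $\omega=dd^c\mu$. Suppose that $\mathbb C^*$ acts algebraically on $M$, and that $f:M\to\mathbb C^m$ is a morphism with $f(t\cdot x)=t^ef(x)$ for some $e\ge1$. The action need not be isometric. We allow $m=0$, with the trivial action.

Fix a base point $o$ and a closed embedding of $M$ in an affine space. Put
$$r(x)=1+\operatorname{dist}(o,x),\qquad\rho(x)=1+|f(x)|^{1/e}+\log^+|x| .$$
Changing the embedding changes $\rho$ by a bounded factor. Our only hypothesis is
$$\rho\le Cr,\qquad-Cr^2\le\mu\le C\rho^2.\tag{G}$$

Take the embedding to be equivariant, close up the graph of $f$ in a product of projective spaces, and resolve equivariantly. This gives a smooth projective $\mathbb C^*$-variety $X\supset M$ and an extension $f:X\to\mathbb P^m=\mathbb C^m\cup H_\infty$. The boundary $D=\bigcup D_i$ has simple normal crossings and supports an ample divisor $\sum m_iD_i$ with all $m_i\ge1$. **Fibers of $f$ are henceforth taken in $X$.**

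Fix a general hyperplane $H\not\ni0$. Let $Z\subset H_N(X)\cong H^N(X)$ be spanned by the classes of compact cycles that lie in $f^{-1}(H_\infty\setminus H)$ or in one of the sets $D_i\setminus f^{-1}(H)$. For $m=0$, both $H$ and $H_\infty$ are empty.

**Theorem 4.1.** *Assume* (G).

1. *If $m=0$, then $\alpha\mapsto[\alpha]$ is an isomorphism $\mathcal H^N(M)\cong H^N_!(M)$.*
2. *If $m\ge1$, then $\dim\mathcal H^N(M)$ is at most the rank of $H_N(f^{-1}(0))\to H_N(X)/Z$.*

### Step 1. Closing up the metric

Let $s_i$ be the canonical section of $\mathcal O(D_i)$, and put $t_i=-\log|s_i|^2$. Choose the Hermitian metrics so that $t_i\ge0$ and so that, with $\varphi=\sum m_it_i$, the form $\omega_0=dd^c\varphi$ extends to a Kähler form on $X$. Each $dd^ct_i$ extends to a smooth form $\Theta_i$. We have
$$1+\varphi\asymp1+\log^+|x|,\qquad|\varphi(t\cdot x)-\varphi(x)|\le C\big(1+\big|\log|t|\big|\big).\tag{4}$$
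The first estimate holds because the coordinates have poles only on $D$, while sections of a very ample multiple of $\sum m_iD_i$ are polynomials on $M$. The second holds for $t$ in a compact set because each $D_i$ is invariant, and in general by iteration.

Choose finitely many cycles of the two permitted kinds that span $Z$. Choose $\eta$ as in Section 3, supported so close to $f^{-1}(H)$ that it vanishes near these cycles and near $f^{-1}(0)$. Such a form is obtained as $dd^c$ of a suitable convex function of $\log|\zeta|$, where $\zeta$ is an affine coordinate on $\mathbb P^m\setminus H$.

On $M$ we have $\eta=dd^c(h\circ f)$, where $h\ge0$ is smooth on $\mathbb C^m$ and $h(z)=\log(1+|z|^2)+O(1)$. For $m=0$, take $\eta=0$ and $h=0$.

For large $R$, use $x\mapsto(\varepsilon/R)\cdot x$ to transport the metric $\omega/R$ to $X\setminus D$. Its potential becomes
$$\mu_R(y)=R^{-1}\mu\big((R/\varepsilon)\cdot y\big).$$
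Let $B_R$ be the image of $\{r\le2R\}$. By (G), we can fix $\varepsilon>0$ so that $\eta=0$ on every $B_R$.

Put $u_R=\varphi+R\,h\circ f$, so that $dd^cu_R=\omega_0+R\eta$. By (G) and (4), there is a constant $c_1>0$ such that
$$u_R<c_1R\ \text{ and }\ \mu_R\ge-CR\ \text{ on }B_R,\qquad\mu_R\le CR\ \text{ on }\{u_R\le(c_1+3)R\}.$$

Let $c_2$ be a large integer, independent of $R$. Let $\widetilde\max$ be a regularized maximum, equal to the maximum when its arguments differ by at least $1$. On $\{u_R<(c_1+3)R\}$ set
$$v_R=\widetilde\max\big(\mu_R,\ c_2(u_R-(c_1+1)R)\big).$$
This function equals $\mu_R$ on $B_R$. It equals the second argument where $u_R\ge(c_1+2)R$, and we extend it to $M$ by that formula. It is strictly plurisubharmonic. The difference $v_R-c_2u_R$ is $O(R)$, and is constant near $D$.

Let $\kappa$ be a smooth convex function with $\kappa=0$ on $(-\infty,0]$ and $\kappa'=1$ on $[1,\infty)$. The form
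$$\tau_{i,R}=dd^c\kappa\big(t_i-(c_1+3)R\big)$$
extends smoothly to $X$. By the Poincaré–Lelong formula it is a fixed multiple of a Thom form of $D_i$. It is supported where $u_R\ge(c_1+3)R$, and it satisfies $\tau_{i,R}\ge-C\omega_0$. It differs from $\Theta_i$ by $dd^c$ of a function of size $O(R)$.

Define
$$\omega_R=dd^cv_R+R\eta+\sum_i\tau_{i,R}.$$
For large $c_2$ this is a Kähler form on $X$. It satisfies $\omega_R\ge R\eta$, and it equals the transported metric $\omega/R$ on $B_R$. Moreover
$$\omega_R=\omega_1+T\eta+dd^c\psi_R,\qquad\|\psi_R\|_\infty\le CR,$$
where $T=(c_2+1)R$ and $\omega_1=c_2\omega_0+\sum\Theta_i$ is a fixed Kähler form. Theorem 3.1, applied to $\omega_1$, and Proposition 2.1 give
$$P(\omega_R)\le CR.\tag{5}$$

### Step 2. Periods of an $L^2$ harmonic form

Let $\alpha\in\mathcal H^N(M)$. Take a cutoff $0\le\chi_R\le1$ that equals $1$ on $\{r\le R\}$, is supported in $\{r<2R\}$, and satisfies $|d\chi_R|\le C/R$. Transport $\chi_R\alpha$ to a form $\alpha_R$ on $X$, and let $a_R$ be its $\omega_R$-harmonic projection.

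Dividing the metric by $R$ preserves $L^2$ norms in degree $N$, and multiplies $\|(d+d^*)\,\cdot\,\|^2$ by $R$. So (5) gives
$$\|\alpha_R-a_R\|^2\le P(\omega_R)\,\|(d+d^*)\alpha_R\|^2\le C\int_{r\ge R}|\alpha|^2\longrightarrow0.\tag{6}$$
The form $T\eta$ is bounded for $\omega_R$, and $\eta\wedge\alpha_R=0$. Hence
$$\|TL[a_R]\|_T\longrightarrow0.\tag{7}$$

From now on, take limits along a fixed nonprincipal ultrafilter on the integers $R$. Let $\mathcal K=\ker L\cap H^N(X)$, which contains $Z$. By Theorem 3.1(2), the limit
$$\ell_\alpha(b)=\lim_R\int_X[a_R]\cup b\qquad(b\in\mathcal K)$$
is finite. It is linear in $\alpha$ and in $b$.

**The map $\alpha\mapsto\ell_\alpha$ is injective.** To see this, apply the same construction to $*\bar\alpha$, obtaining forms $a_R'$. By (6), $\int a_R\wedge a_R'\to\|\alpha\|^2$. Write
$$[a'_R]=b_R+TLy_R+y'_R$$
as in Theorem 3.1(3), keeping only components of total degree $N$. By (7) for $\alpha$, the pairing of $[a_R]$ with $TLy_R$ tends to zero. By (7) for $*\bar\alpha$, we have $\|y_R'\|_T\to0$. The bounded sequence $b_R$ has a limit $b\in\mathcal K$, and $\|b_R-b\|_T\le C|b_R-b|\to0$. Therefore $\ell_\alpha(b)=\|\alpha\|^2$.

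### Step 3. The periods vanish on $Z$

By (6), it suffices to represent each chosen cycle by closed forms that vanish on $B_R$ and have bounded $L^2(\omega_R)$ norm.

Let $U_R=\{u_R\ge(c_1+2)R\}\setminus\operatorname{supp}\eta$, with $u_R=+\infty$ on $D$. This set is disjoint from $B_R$. On it, $\omega_R$ agrees with
$$\Omega_R=c_2\omega_0+\sum_i\tau_{i,R}.$$
For large $c_2$ we have $\Omega_R\ge\omega_0$ on $X$, and each $\tau_{i,R}$ is uniformly bounded for $\Omega_R$. The volume of $\Omega_R$ is independent of $R$, since its class is. It is therefore enough to find representatives supported in $U_R$ that are pointwise bounded for $\Omega_R$.

For a cycle in $f^{-1}(H_\infty\setminus H)$, the set $U_R$ contains a fixed neighbourhood of the cycle, because $h\to\infty$ at $H_\infty$. A fixed Poincaré dual form supported there will do.

For a cycle in $D_i\setminus f^{-1}(H)$, take a Poincaré dual form on $D_i$ supported away from $\operatorname{supp}\eta$. Pull it back to a fixed tubular neighbourhood of $D_i$, and wedge it with $\tau_{i,R}$. For large $R$, the result has the required properties.

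Thus $\mathcal H^N(M)$ embeds in $(\mathcal K/Z)^*$.

### Step 4. The case $m=0$

Here $L=0$ and the Hodge norm is independent of $R$. Put $a=\lim[a_R]$. By (6), $a|_M=[\alpha]$. By Step 3, $a$ restricts to zero on each $D_i$, and hence on $D$ by (F4). So $a$ comes from $H^N_c(M)$, and $[\alpha]\in H^N_!(M)$.

The same holds for $a'=\lim[a'_R]$. If $[\alpha]=0$, then $\|\alpha\|^2=\int a\cup a'=0$, because $a|_M=0$ and $a'$ has a representative with compact support in $M$. Surjectivity is (F1). This proves statement 1.

### Step 5. The case $m\ge1$

It remains to show that $\mathcal K$ is spanned by cycles in $f^{-1}(0)$ and in $f^{-1}(H_\infty\setminus H)$. Decompose $Rf_*\mathbb C$ on $\mathbb P^m$ as in (F2). Since $L$ preserves the summands, consider a nonzero $b\in H^j(\mathbb P^m,\mathcal P)$ with $Lb=0$. Hard Lefschetz gives $j\ge0$.

For a hyperplane $\iota:\Pi\hookrightarrow\mathbb P^m$, the operator $L$ factors, up to a scalar, as
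$$H^j(\mathbb P^m,\mathcal P)\to H^j(\Pi,\iota^*\mathcal P)\to H^{j+2}(\Pi,\iota^!\mathcal P)\to H^{j+2}(\mathbb P^m,\mathcal P).$$
The last map is injective, since $H^{j+1}(\mathbb P^m\setminus\Pi,\mathcal P)=0$ by (F3). Suppose that the natural map
$$\iota^*\mathcal P\to\iota^!\mathcal P[2]\tag{8}$$
is an isomorphism. Then $b|_\Pi=0$, so $b$ comes from $H^j_c(\mathbb P^m\setminus\Pi,\mathcal P)$.

*Suppose that $\mathcal P$ is supported in $H_\infty$.* Take $\Pi=H$. Then (8) is an isomorphism, because the general hyperplane $H$ is transverse to a stratification. So $b$ comes from $H_c^j(H_\infty\setminus H,\mathcal P)$. By base change for $!$-restriction to $H_\infty$, this group is a summand of the homology of $f^{-1}(H_\infty\setminus H)$.

*Suppose that $\mathcal P$ is not supported in $H_\infty$.* Take $\Pi=H_\infty$. The sheaf $\mathcal P$ is the intermediate extension of its restriction to $\mathbb C^m$. It is $\mathbb C^*$-equivariant, being a summand of a perverse sheaf equivariant for this connected group.

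Near $H_\infty$ there are invariant charts $V\times\mathbb C$ in which $t$ acts on the last coordinate by $t^{-e}$. On $V\times\mathbb C^*$, equivariance shows that $\mathcal P$ is a sum of products $\mathcal Q\boxtimes\mathcal L[1]$, with $\mathcal L$ a rank one local system of finite order. If $\mathcal L$ is trivial, the intermediate extension is pulled back from $V$, and (8) is an isomorphism on it. If $\mathcal L$ is nontrivial, it contributes zero to both sides of (8).

So $b$ is represented by a compact cycle in $f^{-1}(\mathbb C^m)$. The action moves this cycle into an arbitrarily small neighbourhood of $f^{-1}(0)$. It is therefore homologous to a cycle in $f^{-1}(0)$. This completes the proof of Theorem 4.1. ∎

## 5. Higgs bundles: proof of Theorem B

Let $\Sigma$ be the Riemann surface and $g$ its genus. We use the following facts of nonabelian Hodge theory [Hi1, Co, Si].

In the complex structure $J$, the space $\mathcal M$ is the smooth affine variety
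$$\Big\{(A_i,B_i)\in SL_n(\mathbb C)^{2g}:\ \prod[A_i,B_i]=e^{2\pi id/n}\Big\}\big/\!\!\big/SL_n(\mathbb C).$$
Hitchin's metric is complete, and a positive multiple $\mu$ of $\|\Phi\|^2_{L^2}$ is a Kähler potential, where $\Phi$ is the Higgs field. Up to a constant factor, $\mu$ is the energy of the equivariant harmonic map $\widetilde\Sigma\to SL_n(\mathbb C)/SU(n)$. This map minimizes energy among equivariant maps.

As affine coordinates $x_j$, take finitely many traces of words that generate the invariants of $2g$ matrices. We verify (G) with $m=0$.

**The bound $\rho\le Cr$.** The function $\|\Phi\|_{L^2}$ is Lipschitz for the quotient $L^2$ metric, so $\mu\le Cr^2$. The target of the harmonic map has nonpositive curvature. Bochner's formula and the mean value inequality therefore bound its energy density by $C\mu$. Each fixed word thus moves some point of the symmetric space by at most $Cr$, so its trace has modulus at most $e^{Cr}$.

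**The bound $0\le\mu\le C\rho^2$.** Represent $x$ by a tuple of least norm in its closed orbit. The tuples that have least norm in their orbits form a closed cone. On this cone the invariants vanish simultaneously only at $0$. By homogeneity and compactness, our tuple has norm at most $C\max_j|x_j|^{1/\deg x_j}$.

Since the determinants are $1$, each generator moves the base point of the symmetric space by at most $C\rho$. Triangulate a fundamental polygon. Map its vertices to the orbit of the base point and its edges to geodesics, and fill the triangles by geodesic coning. By nonpositive curvature, this gives an equivariant map with Lipschitz constant at most $C\rho$. Hence $\mu\le C\rho^2$.

Theorem 4.1 now identifies $\mathcal H(\mathcal M)$ with $H_!(\mathcal M)$ in the middle degree. In other degrees $\mathcal H^j(\mathcal M)=0$ by [Hi2, §4.1].

It remains to see that $H_c^*(\mathcal M)\to H^*(\mathcal M)$ is zero. Decompose this map under $\Gamma=\operatorname{Pic}^0(\Sigma)[n]$. The invariant part vanishes by Heinloth's theorem [He, Theorem 1].

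For a nontrivial character of $\Gamma$, let $\gamma\ne1$ be the element corresponding to it under the Weil pairing. Maulik and Shen [MS, Theorem 0.3] identify the isotypic parts of the Hitchin direct images of $\mathcal M$ and of the fixed locus $\mathcal M^\gamma$, up to a shift, as complexes on the Hitchin base. So it suffices to show that $H^*_!(\mathcal M^\gamma)=0$.

The space $\mathcal M^\gamma$ is a finite quotient of a moduli space of Higgs bundles on a cyclic étale cover $\Sigma'\to\Sigma$ [MS, §0.2]. In that moduli space, the trace of the Higgs field splits off as a direct factor the nonzero vector space
$$\ker\big(H^0(\Sigma',K_{\Sigma'})\to H^0(\Sigma,K_\Sigma)\big).$$
Hence $H_!^*=0$ by the Künneth formula. ∎

## 6. Monopoles: proof of Theorem A

### 6.1. Nahm data and rational maps

Put $M=\widetilde M^0_k$ and $N=2k-2$. We recall its standard descriptions [AH, Do, HMM, Na, Hi2].

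By Nakajima's isometry, $M$ is, up to scale, the moduli space with its $L^2$ metric of solutions $T_0,\dots,T_3:(0,2)\to\mathfrak{su}(k)$ of
$$T_1'+[T_0,T_1]+[T_2,T_3]=0\quad\text{and its cyclic permutations}.$$
At each endpoint, $T_0$ is regular, and $T_1,T_2,T_3$ have simple poles with fixed residues forming an irreducible representation of $\mathfrak{su}(2)$. Gauge transformations are trivial at the endpoints.

Put $A=iT_1$ and $\beta=T_2+iT_3$. Let $u$ and $w$ be the column and row vectors solving
$$u'=-(T_0+A)u,\qquad w'=w(T_0+A),$$
with $u\sim s^{(k-1)/2}v$ at $0$ and $w\sim(2-s)^{(k-1)/2}v'$ at $2$. Here $v,v'$ are fixed extreme weight vectors. Donaldson's rational map is
$$\frac{p(z)}{q(z)}=w(z-\beta)^{-1}u,\qquad q(z)=\det(z-\beta),$$
and it is independent of $s$. With $v$ suitably normalized, it identifies $M$, in its first complex structure, with the affine variety
$$\Big\{(p,q):\ q=z^k+q_2z^{k-2}+\dots+q_k,\quad\deg p<k,\quad\operatorname{Res}(p,q):=\prod_{q(z_i)=0}p(z_i)=1\Big\}.$$

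In the gauge $T_0=0$, the $T_i$ are meromorphic at the endpoints, and their Laurent series have no constant term. Indeed, the residues $\sigma_i$ and the constant terms $c_i$ satisfy $\sum_{j,l}\epsilon_{ijl}[\sigma_j,c_l]=0$. On the spin $J$ summand of $\mathfrak{sl}_k$, this operator has eigenvalues proportional to $J,-1,-J-1$. None is zero, since $J\ge1$.

Consequently, for a constant $c$ depending only on $k$, the limit
$$\mu=\lim_{\epsilon\to0}\Big(\int_\epsilon^{2-\epsilon}\big(2|T_1|^2+|T_2|^2+|T_3|^2\big)\,ds-\frac{2c}\epsilon\Big)\tag{9}$$
exists.

Hitchin [Hi2, §4.2] computes the differential of the moment map for rotation about an axis, and shows that it has linear growth. His formula says that, for the second and third axes, the moment maps are the finite parts of $\frac12\int(|T_1|^2+|T_3|^2)$ and $\frac12\int(|T_1|^2+|T_2|^2)$. By [HKLR], each is a Kähler potential for the first complex structure. After a constant rescaling of the metric we therefore have
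$$\omega=dd^c\mu,\qquad|\mu|\le Cr^2.$$

Let $\mathbb C^*$ act by $t\cdot(p,q)=(p(z/t),t^kq(z/t))$. Put $e=k!$ and
$$f=\big(q_2^{e/2},\dots,q_k^{e/k}\big):M\to\mathbb C^{k-1}.$$
We use the coefficients of $p$ and $q$ as affine coordinates.

### 6.2. The growth condition

**Lemma 6.1.** $\rho\le Cr$.

*Proof.* Lifting a minimizing geodesic horizontally, we represent the point by Nahm data $T$ with $\|T-T^o\|_{L^2}\le Cr$, where $T^o$ represents the base point. On $(0,3/2]$,
$$(\log|u|)'\le\|A\|_{\rm op}\le\frac{k-1}{2s}+C+|T_1-T_1^o| .$$
Hence $|u|\le e^{Cr}$ on $[1/2,3/2]$, and likewise $|w|\le e^{Cr}$. At some point of this interval, $|\beta|\le Cr$. Evaluate $q=\det(z-\beta)$ and $p=w\operatorname{adj}(z-\beta)u$ at that point. We find that $|q_j|\le Cr^j$, and that the coefficients of $p$ have modulus at most $e^{Cr}$. ∎

**Lemma 6.2.** $\mu\le C\rho^2$.

*Proof.* We use Donaldson's variational form of Nahm's equations [Do]. In the gauge $T_0=0$ they read
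$$\beta'+[A,\beta]=0,\qquad2A'+[\beta,\beta^*]=0 .$$
Solve $g'=-Ag$ with $g(1)=1$, and put $h=g^*g$. Write $B,u_1,w_1$ for the values of $\beta,u,w$ at $s=1$. Then $\beta=gBg^{-1}$, $u=gu_1$ and $w=w_1g^{-1}$. The integrand in (9) is
$$\mathcal E(h)=\tfrac12\operatorname{tr}(h^{-1}h')^2+|B|_h^2,$$
and the second equation is its Euler–Lagrange equation.

The space of Hermitian metrics has nonpositive curvature, and $|B|_h^2$ is geodesically convex on it. So $\int\mathcal E$ is convex along pointwise geodesic homotopies. For any piecewise smooth path $\tilde h=\exp_h\xi$, this gives
$$\int_\epsilon^{2-\epsilon}\mathcal E(\tilde h)\ \ge\ \int_\epsilon^{2-\epsilon}\mathcal E(h)+\big[\langle h',\xi\rangle\big]_\epsilon^{2-\epsilon}.\tag{10}$$
We construct a comparison path. Put $\delta=1/(2\rho)$.

*The ends.* Write $A=a/s+O(s)$ and $\beta=b/s+O(s)$. Then $[a,b]=b$, and $v,bv,\dots,b^{k-1}v$ is an orthogonal basis of eigenvectors of $a$. Since the constant terms vanish,
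$$\beta^ju=s^{(k-1)/2-j}\big(b^jv+O(s^2)\big).$$
For $0<s\le\delta$, let $\tilde h(s)$ be the metric in which the vectors $B^ju_1$, $0\le j<k$, are orthogonal with lengths $s^{(k-1)/2-j}|b^jv|$. Then $\operatorname{dist}(h,\tilde h)=O(s^2)$ and $|h'|=O(1/s)$. The constants in these $O$-terms may depend on the monopole. We use them only to see that the boundary term in (10) tends to zero.

In the basis $B^ju_1$, the matrix $B$ is the companion matrix of $q$. After normalizing the basis for $\tilde h(s)$, its subdiagonal has squared norm $|b|^2/s^2$. The entries of its last column have size at most $C|q_j|s^{j-1}\le C\rho$. The kinetic term is exactly $2|a|^2/s^2$. Since $c=2|a|^2+|b|^2$, we obtain
$$\mathcal E(\tilde h)\le c/s^2+C\rho^2\quad(0<s\le\delta),\qquad|B|_{\tilde h(\delta)}\le C\rho ,$$
with $C$ depending only on $k$. On $[2-\delta,2)$, define the dual metric of $\tilde h$ in the same way, using the covectors $w_1B^j$. The same estimates hold there.

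*The middle.* In the orthonormal bases for $\tilde h(\delta)$ and $\tilde h(2-\delta)$, the identity map has entries
$$\delta^{\,i+j-(k-1)}\,w_1B^{i+j}u_1\qquad(0\le i,j<k),$$
up to fixed factors on the rows and columns. The numbers $w_1B^ju_1$ are the Laurent coefficients of $p/q$ at infinity, and so are polynomials in the coefficients of $p$ and $q$. The entries therefore have modulus at most $e^{C\rho}$.

In the determinant the powers of $\delta$ cancel, and the Hankel determinant $\det(w_1B^{i+j}u_1)$ equals $\pm\operatorname{Res}(p,q)=\pm1$. So the inverse matrix is also bounded by $e^{C\rho}$. Thus
$$\operatorname{dist}\big(\tilde h(\delta),\tilde h(2-\delta)\big)\le C\rho .$$
Join these two metrics by a geodesic of constant speed on $[\delta,2-\delta]$. Its speed is at most $C\rho$. By convexity, $|B|_{\tilde h}\le C\rho$ along it. Hence $\mathcal E(\tilde h)\le C\rho^2$ there.

Subtracting $2c/\epsilon$ in (10) and letting $\epsilon\to0$ gives $\mu\le C\rho^2$. ∎

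So (G) holds, and Theorem 4.1(2) applies.

### 6.3. Counting cycles

When $q=z^k$, the resultant is $p(0)^k$. Thus $f^{-1}(0)\cap M$ has $k$ components
$$F_\zeta=\{q=z^k,\ p(0)=\zeta\}\cong\mathbb C^{k-1},\qquad\zeta^k=1,$$
each of real dimension $N$. Every other component of $f^{-1}(0)$ lies in some $D_i\setminus f^{-1}(H)$. By (F4), the image of $H_N(f^{-1}(0))$ in $H_N(X)/Z$ is spanned by the $k$ classes $[\overline F_\zeta]$.

We find relations by moving these cycles into other fibers, as Heinloth [He] does for the Hitchin map. Let $l\ge2$ divide $k$, and let $\theta^{k/l}=1$. For $t\in\mathbb C$, consider
$$V_t=\Big\{(p,q):\ q=(z^l-t^l)^{k/l},\quad\prod_{\xi^l=1}p(t\xi)=\theta\Big\}.$$
The roots of $q$ sum to zero, and $\operatorname{Res}(p,q)=\theta^{k/l}=1$. So $V_t\subset M$. The family is smooth over $\mathbb C$ along $t=0$, with
$$V_0=\bigcup_{\zeta^l=\theta}F_\zeta .$$

Take the closure of $\bigcup_{t\neq0}V_t\times\{t\}$ in $X\times\mathbb P^1$. Its fibers over $0$ and $\infty$ are homologous cycles in $X$.

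* The fiber over $0$ is $\sum_{\zeta^l=\theta}\overline F_\zeta$ plus an algebraic cycle in $D\cap f^{-1}(0)$. The class of that extra cycle lies in $Z$.
* The fiber over $\infty$ lies over a single point of $H_\infty$, depending only on $l$. The general hyperplane $H$ avoids these finitely many points, so the class of this fiber also lies in $Z$.

Therefore
$$\sum_{\zeta^l=\theta}[\overline F_\zeta]=0\quad\text{in }H_N(X)/Z.$$

These are the sums over all cosets of all nontrivial subgroups of the cyclic group $\{\zeta:\zeta^k=1\}$. In its group algebra they span the isotypic lines of the non-faithful characters. The quotient has dimension $\phi(k)$, the number of faithful characters. Theorem 4.1 gives
$$\dim\mathcal H^{2k-2}(\widetilde M_k^0)\le\phi(k).$$

Segal and Selby [SS] proved that $\mathcal H^{2k-2}_\ell\neq0$ for each of the $\phi(k)$ residues $\ell$ coprime to $k$. Hence each of these spaces is one-dimensional, and all the other $\mathcal H_\ell^{2k-2}$ vanish. The remaining degrees vanish by [Hi2, §4.2]. This proves Theorem A. ∎
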